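# Trapped surfaces force timelike incompleteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Penrose's singularity theorem produces an incomplete null geodesic. We prove that the same hypotheses, with nothing added, also produce incomplete timelike geodesics. The main step is a sharp bound on proper time that uses only the null energy condition. The argument extends to locally Lipschitz metrics, where it gives both timelike incompleteness and Penrose's original conclusion.

## 1. Introduction

Throughout, $(M,g)$ is a connected, time-oriented spacetime of dimension $m+2\ge3$ and signature $(-,+,\dots,+)$. We write $\langle\cdot,\cdot\rangle$ for $g$ and $\tau$ for the time separation, and we fix a complete Riemannian metric $\mathsf h$. The null energy condition (NEC) is $\operatorname{Ric}(X,X)\ge0$ for all null $X$.

A *surface* is a smooth embedded spacelike submanifold of codimension two, without boundary. Its expansion along a future null normal $\ell$ is $\theta(\ell)=-\sum_i\langle\nabla_{e_i}e_i,\ell\rangle$, where $(e_i)$ is an orthonormal tangent frame. A nonempty compact surface is *trapped* if $\theta(\ell)<0$ for all such $\ell$.

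A *ray* is a future-inextendible, affinely parametrized causal geodesic $\sigma:[0,b)\to M$ that maximizes length between any two of its points. It is *incomplete* if $b<\infty$. A *null $S$-ray* is a ray that starts on $S$ and never meets $I^+(S)$.

### Previous results

Penrose [P] proved that a globally hyperbolic spacetime with the NEC, a noncompact Cauchy hypersurface and a trapped surface is null geodesically incomplete. This does not say that any freely falling observer has finite lifetime, since null incompleteness does not in general imply timelike incompleteness [Ge, B]. The Hawking–Penrose theorem [HP] does not determine the causal type of its incomplete geodesic.

García-Heveling [GH] pointed out that the timelike question had remained open. He proved timelike incompleteness from a trapped surface, the strong energy condition and a condition on radial tidal forces. Burgos, García-Heveling and Graf [BGG, §3.2] localized the tidal condition. These theorems restrict sectional curvatures, so they do not cover general vacuum spacetimes.

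In low regularity, Penrose's theorem is known for $C^{1,1}$ metrics [KSV] and for $C^1$ metrics [Gr] (see also [EMOO]). Hawking's theorem is known for Lipschitz metrics [CGHKS], and that paper leaves the Penrose case open. The version for continuous metrics in [CMM] takes a gauge encoding the null parametrization as part of the data, and assumes an energy condition relative to it. The paper [BGG] proposes to parametrize null geodesics as limits of timelike ones. It shows that this can be ambiguous in Lorentzian length spaces, and asks for a Penrose theorem based on timelike geodesics.

### New results

**Theorem A.** *Let $(M,g)$ be a smooth globally hyperbolic spacetime that satisfies the NEC and has a noncompact Cauchy hypersurface. If $S$ is a trapped surface, then $I^+(S)$ contains an incomplete timelike ray. In particular, $(M,g)$ is future timelike geodesically incomplete.*

For example, every globally hyperbolic development of noncompact vacuum initial data containing a trapped surface is timelike incomplete, for any cosmological constant.

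Theorem A follows from a statement that uses only one null expansion at one point.

**Theorem B.** *Let $(M,g)$ be smooth and globally hyperbolic, and assume the NEC. Let $S$ be any surface, and let $\ell,\underline\ell$ be future null normals at $p\in S$ with $\langle\ell,\underline\ell\rangle=-1$ and $\theta(\ell)<0$. Put $R_0=m/|\theta(\ell)|$ and $p_\delta=\exp_p(-\delta\underline\ell)$.*

*(i) We have*
$$\limsup_{\delta\downarrow0}\ \sup_{q\notin I^+(S)}\frac{\tau(p_\delta,q)^2}{2\delta}\le R_0.\tag{1}$$

*(ii) If $\gamma$ is a null $S$-ray with $\gamma'(0)=\ell$, then there are timelike rays $\sigma_k:[0,b_k)\to M$ with $\sigma_k'(0)\to\ell$ and $\limsup b_k\le R_0$.*

The constant in (1) is sharp. For a round sphere of radius $R_0$ in Minkowski space, with $\ell=\partial_t-\partial_r$ and $q$ the tip of its ingoing light cone, $\tau(p_\delta,q)^2=2R_0\delta$. Part (ii) says that Penrose's null ray is a limit of incomplete timelike rays which asymptotically obey his bound on the affine length.

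**Theorem C.** *Let $g$ be locally Lipschitz and globally hyperbolic, with a noncompact Cauchy hypersurface. Assume the distributional NEC, and let $S$ be a trapped surface (see §6.1). Then there are timelike rays $\sigma_k:[0,b_k)\to M$ with $\sup b_k<\infty$ that converge in $C^1_{\rm loc}$ to an incomplete null $S$-ray. In particular, $(M,g)$ is both timelike and null geodesically incomplete.*

The null ray in Theorem C carries a parametrization of exactly the kind proposed in [BGG]. We make no claim about general Lorentzian length spaces.

Under their curvature hypotheses, [GH] and [BGG] bound the length of *every* timelike curve from $S$. This is false under Penrose's hypotheses. In the Einstein spacetime $-dt^2+e^{-2t}(dx^2+dy^2+dz^2)$ on $\mathbb R^2\times\mathbb T^2$, the tori are trapped but the $t$-lines are future complete.

**Idea of the proof.** We perturb $S$ to a family of surfaces that are still converging. Each emits a light front whose area element cannot grow. An observer who received all these signals with a large redshift would have to see them spread over more than the whole sky. This bounds the observer's proper time. The argument combines the sliding paraboloids of the Alexandrov–Bakelman–Pucci method (cf. [C]) with a form of Etherington's reciprocity law [E].

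## 2. Standard facts

Until §6, $g$ is smooth and globally hyperbolic. Thus $M$ is strongly causal, the relation $\le$ is closed, $\tau$ is finite and continuous, and causally related points are joined by maximizing geodesics. We also use the following facts.

**(F1)** A causal curve from a surface $\Sigma$ to a point $q\notin I^+(\Sigma)$ is, up to parametrization, a null geodesic normal to $\Sigma$ with no focal point before $q$ [O, Thm. 10.51].

**(F2)** Let $\gamma:[0,s]\to M$ be a future null geodesic. Let $\beta_0,\beta_1$ be smooth curves starting at $\gamma(0)$ and $\gamma(s)$. If $\langle\beta_1'(0),\gamma'(s)\rangle<\langle\beta_0'(0),\gamma'(0)\rangle$, then $\beta_0(h)\ll\beta_1(h)$ for small $h>0$.

To see this, take a variation $\gamma_h$ with these end curves whose variation field $V$ has $\langle V,\gamma'\rangle$ affine. At $h=0$ we have $\partial_h\langle\gamma_h',\gamma_h'\rangle=2\langle V',\gamma'\rangle<0$.

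**(F3)** Let $A(\lambda)$ be the area element of a normal null congruence of a surface, and let $f=A^{1/m}$. Then $f'(0)=\theta f(0)/m$. Before the first focal point, Raychaudhuri's equation gives
$$f''\le-\tfrac1m\operatorname{Ric}(\gamma',\gamma')f.$$

**(F4)** If $S$ is nonempty and compact and the Cauchy hypersurfaces are noncompact, then the closed set $J^+(S)\setminus I^+(S)$ is noncompact.

This is Penrose's topological argument. The set equals $\partial I^+(S)$, a nonempty achronal topological hypersurface. Its projection to a Cauchy hypersurface along a timelike vector field is open, by invariance of domain. If the set were compact, the projection would be onto.

## 3. An inequality for proper time

No curvature assumption is made in this section.

### 3.1 Screens

Fix $R,r>0$ and set
$$K=\{(t,y)\in\mathbb R\times\mathbb R^m:\ -2r^2/R\le t\le0,\ |y|\le3r\},$$
$$B=\{a\in\mathbb R^m:|a|<r\},\qquad \psi_a(y)=\frac{|y-a|^2}{2R}.$$
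Let $T$ be the interior of $K$ in $\mathbb R^{m+1}$. Suppose a neighbourhood of $K$ is smoothly embedded in $M$, with $\{t=0\}$ mapped into $S$. We identify $K$ with its image and write $p_\delta=(-\delta,0)$. The *leaves* are the sets
$$\Sigma_{u,a}=\{(t,y)\in T:\ t=u+\psi_a(y)\},\qquad u\in\mathbb R,\ a\in B.$$

We call $K$ a *screen* if the leaves are spacelike and the following two conditions hold.

- **(S1)** Either $\partial_t$ is future timelike, or $T$ is null and the $t$-lines are its future-directed null geodesic generators.
- **(S2)** A future null geodesic that leaves a leaf normally, and transversally to $T$, never returns to $K$.

Assume that $K$ is a screen. Normalize the geodesics in (S2) by $\langle\gamma'(0),\partial_t\rangle=-1$. They form a smooth family $\gamma_z(\lambda)$, where $z=(u,a,y)$ specifies the leaf and the starting point. In the timelike case $z$ also records one of the two sides of $T$. Normality to the leaf means that
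$$\langle\gamma_z'(0),\partial_{y^i}\rangle=(y^i-a^i)/R,\tag{2}$$
where $\partial_{y^i}$ is the coordinate field of $(t,y)$.

For a tangent vector $Z$ to the parameter space, let $J_Z$ be the corresponding Jacobi field along $\gamma_z$. Let $Y_i=\partial\gamma_z/\partial y^i$, with $u,a$ fixed, and put
$$A_z(\lambda)=\sqrt{\det\langle Y_i(\lambda),Y_j(\lambda)\rangle}.$$
This is the area element of the normal congruence of the leaf.

All the geodesics are null, so $\langle J_Z',\gamma_z'\rangle=0$. Hence the one-form $\alpha(Z)=\langle J_Z,\gamma_z'\rangle$ is independent of $\lambda$. Evaluating at $\lambda=0$, using (2) and $t=u+\psi_a(y)$, gives
$$\alpha=-dt+\frac{(y-a)\cdot dy}{R}=-du+\frac{(y-a)\cdot da}{R}.\tag{3}$$
In particular $Y_i\perp\gamma_z'$. Since the connection is torsion-free,
$$d\alpha(Z_1,Z_2)=\langle J_{Z_1}',J_{Z_2}\rangle-\langle J_{Z_1},J_{Z_2}'\rangle.$$
By (3), $d\alpha=R^{-1}\sum_i dy^i\wedge da^i$. Therefore, at every $\lambda$,
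$$\langle J_Z',Y_i\rangle-\langle J_Z,Y_i'\rangle=-\frac{da^i(Z)}R.\tag{4}$$

### 3.2 Contact geodesics

For $a\in B$ and $q\in M$, define
$$u_a(q)=\max\{t-\psi_a(y):\ (t,y)\in K\cap J^-(q)\},$$
with $\max\emptyset=-\infty$. This function is upper semicontinuous in $(a,q)$ and nondecreasing along future causal curves.

Fix $0<\delta\le r^2/(2R)$. For $q\in I^+(p_\delta)$ we have
$$-\delta-\frac{|a|^2}{2R}\le u_a(q)\le0.\tag{5}$$

**Lemma 1.** *Let $q\in I^+(p_\delta)\setminus(J^+(S)\cup K)$ and $a\in B$. Then $q=\gamma_z(s)$ for some $s>0$ and some $z=(u,a,y)$ with $u=u_a(q)$. Any such geodesic has no focal point before $q$.*

We call $\gamma_z|_{[0,s]}$ a *contact geodesic* for $(a,q)$.

*Proof.* Let $(t,y)$ attain the maximum $u=u_a(q)$. Since $q\notin J^+(S)$, we have $t<0$. By (5), $t\ge-r^2/R$ and $\psi_a(y)\le r^2/R$, so $|y|<3r$. Thus $(t,y)\in T$.

We have $q\notin I^+(\Sigma_{u,a})$. Otherwise a point of the leaf could be moved slightly in the direction $\partial_t$ while staying in $I^-(q)$, which would increase the maximum. By (F1), a causal curve from $(t,y)$ to $q$ is a null geodesic normal to the leaf, and no such geodesic has a focal point before $q$.

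If $T$ is timelike, this geodesic is automatically transversal to $T$. If $T$ is null, the only other possibility is the $t$-line. In that case $(t+h,y)\le q$ for small $h>0$, contradicting maximality. ∎

### 3.3 The inequality

We write $|\cdot|$ for Lebesgue measure and $|\mathbb S^m|$ for the volume of the unit sphere.

**Proposition 2.** *Let $c:[0,L]\to M$ be a smooth unit-speed future timelike curve with $c(0)=p_\delta$ and $c(L)\notin J^+(S)$. Let $\kappa>0$, and let $G\subset B\times(0,L)$ be Borel. Suppose that for every $(a,v)\in G$ we have $c(v)\notin K$, and some contact geodesic for $(a,c(v))$ satisfies $A_z(s)\le\kappa$. Then, with $G_a=\{v:(a,v)\in G\}$,*
$$\int_B\frac{|G_a|^{m+1}}{\big(\delta+|a|^2/(2R)\big)^m}\,da\le\kappa R^m|\mathbb S^m|\,L.\tag{6}$$

*Proof.* Define the nonnegative Borel function
$$D(a,v)=\liminf_{k\to\infty}k\big[u_a(c(v+1/k))-u_a(c(v))\big].$$
By monotonicity and (5),
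$$\int_0^LD(a,v)\,dv\le\delta+\frac{|a|^2}{2R}.\tag{7}$$

**Step 1: reciprocity.** Fix $v$, and put $q=c(v)$ and $U=c'(v)$. Identify $\mathbb S^m$ with the unit sphere in $U^\perp$. Let $O$ be the set of $\nu\in\mathbb S^m$ for which there are $z$, $s>0$ and $\omega>0$ with
$$\gamma_z(s)=q,\qquad\gamma_z'(s)=\omega\,(U+\nu).\tag{8}$$
By (S2), the direction $\nu$ determines the starting point on $T$. The normalization then determines $s$ and $\omega$, and (2) determines $a$, hence $z$. By transversality and the implicit function theorem, $O$ is open and $z,s,\omega$ are smooth on $O$. In particular we obtain a smooth map $\mathbf a:O\to B$, the $a$-component of $z$.

Let $\xi\in T_\nu\mathbb S^m$ and $Z=dz(\xi)$. Differentiating (8) gives
$$J_Z(s)\in\mathbb R\gamma_z'(s),\qquad J_Z'(s)\in\omega\xi+\mathbb R\gamma_z'(s).$$
Both $Y_i$ and $Y_i'$ are orthogonal to $\gamma_z'$. So (4) at $\lambda=s$ reads
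$$d\mathbf a^i(\xi)=-R\omega\,\langle\xi,Y_i(s)\rangle.$$
Since $\gamma_z'(s)^\perp=T_\nu\mathbb S^m\oplus\mathbb R\gamma_z'(s)$, the projections of the $Y_i(s)$ to $T_\nu\mathbb S^m$ have the same Gram matrix as the $Y_i(s)$. Hence
$$|\det d\mathbf a|=R^m\omega^mA_z(s).\tag{9}$$

**Step 2: redshift.** Suppose (8) describes a contact geodesic for $(a,q)$, starting at $(t,y)$. Then $\langle\gamma_z'(s),U\rangle=-\omega$ and $\langle\gamma_z'(0),\partial_t\rangle=-1$. For $\mu<\omega$, (F2) gives $(t+\mu h,y)\ll c(v+h)$ for small $h>0$. Thus $u_a(c(v+h))\ge u_a(q)+\mu h$, and so
$$D(a,v)\ge\omega.$$

**Step 3: integration over the sky.** Consider the Borel set
$$E=\{\nu\in O:\ A_z(s)\le\kappa,\ \ \omega\le D(\mathbf a(\nu),v)\}.$$
By Step 2, $\mathbf a(E)$ contains $G^v=\{a:(a,v)\in G\}$. The area formula and (9) give
$$\int_{G^v}D(a,v)^{-m}\,da\le\int_E\omega^{-m}\,|\det d\mathbf a|\,d\nu\le\kappa R^m|\mathbb S^m|.\tag{10}$$
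On the other hand, Hölder's inequality gives
$$|G_a|^{m+1}\le\Big(\int_{G_a}D\,dv\Big)^m\int_{G_a}D^{-m}\,dv.$$
Insert (7), divide by $(\delta+|a|^2/(2R))^m$ and integrate over $a$. Tonelli's theorem and (10) then give (6). ∎

The substitution $a=\sqrt{2R\delta}\,w$ gives
$$\int_B\Big(\delta+\frac{|a|^2}{2R}\Big)^{-m}da=\Big(\frac R{2\delta}\Big)^{m/2}|\mathbb S^m|\,\chi(\delta),$$
where
$$\chi(\delta)=\frac1{|\mathbb S^m|}\int_{|w|<r/\sqrt{2R\delta}}\Big(\frac2{1+|w|^2}\Big)^mdw.$$
The last integrand is the volume element of $\mathbb S^m$ in stereographic coordinates, so $\chi(\delta)\to1$ as $\delta\to0$. When $G$ has full measure, (6) becomes
$$L^2\le2R\delta\,\big(\kappa/\chi(\delta)\big)^{2/m}.\tag{11}$$

## 4. Proof of Theorem B(i)

Fix $R>R_0$ and $\kappa>1$. Choose coordinates $y$ on $S$ that are centred and orthonormal at $p$. Extend $\underline\ell$ to a local null normal field, and use the embedding
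$$(t,y)\mapsto\exp_y\big(t\,\underline\ell(y)\big).$$
Near $p$ its image is a null hypersurface, and $(-\delta,0)$ is the point $p_\delta$ of the theorem.

A small piece of this hypersurface is achronal in $M$. Indeed, in a small neighbourhood, future timelike curves cross it in one direction only, and hence at most once. Strong causality excludes curves that leave the neighbourhood and return.

For small $r$, the set $K$ is therefore an achronal screen. To check (S2), note that a transversal null geodesic forms a corner with the generator through its starting point. All its later points lie in $I^+(T)$, which is disjoint from $K$. Achronality also gives $I^+(p_\delta)\cap K=\emptyset$.

The graph $t=\psi_0(y)$ is tangent to $S$ at $p$. Its second fundamental form there is that of $S$ plus $R^{-1}\delta_{ij}\partial_t$. Its expansion along $\ell$ is therefore
$$\theta(\ell)+\frac mR<0,\tag{12}$$
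and its area element at $p$ is $1$. As $r\to0$, all parameters $(u,a,y)$ tend to zero uniformly. So we can fix $r$ such that every $\gamma_z$ has negative initial expansion and $A_z(0)\le\kappa$.

By the NEC, (F3) and Lemma 1, every contact geodesic satisfies $A_z(s)\le\kappa$.

Let $q\in I^+(p_\delta)\setminus J^+(S)$. Apply Proposition 2 to a maximizing geodesic from $p_\delta$ to $q$, with $G=B\times(0,L)$. By (11),
$$\tau(p_\delta,q)^2\le2R\delta\,\big(\kappa/\chi(\delta)\big)^{2/m}.$$
This bound is trivial if $q\notin I^+(p_\delta)$. It extends to every $q\notin I^+(S)$ by continuity, because $I^-(q)$ is then disjoint from $J^+(S)$. Let $\delta\to0$, and then let $\kappa\downarrow1$ and $R\downarrow R_0$. ∎

## 5. From bounded proper time to incomplete rays

The qualitative principle behind this section, that finite compactness is equivalent to completeness of timelike rays, is the subject of [HR]. We need a quantitative form, which we prove directly.

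**Lemma 3.** *Let $x:[\delta_0,\delta_1]\to M$ be a smooth past-directed timelike curve with $x(\delta_0)\ll q$. Then for some $\delta\in[\delta_0,\delta_1]$ there is a maximizing geodesic $\sigma:[0,b]\to M$ from $x(\delta)$ to $q$ with*
$$\langle\sigma'(0),x'(\delta)\rangle=1,\qquad b\le\frac{\tau(x(\delta_1),q)^2}{2(\delta_1-\delta_0)}.$$

*Proof.* The function $F(\delta)=\frac12\tau(x(\delta),q)^2$ is positive and nondecreasing. It therefore has an interior point of differentiability with $F'(\delta)\le F(\delta_1)/(\delta_1-\delta_0)$. Let $\tilde\sigma:[0,1]\to M$ be a maximizing geodesic from $x(\delta)$ to $q$. Moving its initial point along $x$, the first variation of length gives
$$F'(\delta)\ge\langle\tilde\sigma'(0),x'(\delta)\rangle=:b>0.$$
Take $\sigma(\lambda)=\tilde\sigma(\lambda/b)$. ∎

**Lemma 4.** *Let $\sigma_j$ be maximizing future causal geodesics on intervals $[0,b_j]$ or $[0,b_j)$, with $\sigma_j'(0)\to V\ne0$. Suppose that no compact set contains infinitely many of them. Then a subsequence converges in $C^1_{\rm loc}$ to a ray $\sigma:[0,b)\to M$ with $b\le\limsup b_j$.*

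*Proof.* The $\mathsf h$-lengths tend to infinity. On each compact set the geodesic equation gives $|\nabla^{\mathsf h}_{\sigma_j'}\sigma_j'|\le C|\sigma_j'|^2$. Thus $\log|\sigma_j'|_{\mathsf h}$ and the direction of $\sigma_j'$ are uniformly Lipschitz functions of $\mathsf h$-arclength on bounded intervals.

Arzelà–Ascoli gives a causal $C^1_{\rm loc}$ limit of infinite $\mathsf h$-length, which is therefore inextendible. The limit is a geodesic, and it is maximizing by continuity of $\tau$. Affine length is the integral of $|\sigma'|_{\mathsf h}^{-1}$ with respect to $\mathsf h$-arclength, so Fatou's lemma gives the bound on $b$. ∎

**Proposition 5.** *Let $x:[0,\delta_*]\to M$ be a smooth past-directed timelike curve. Let $q_j$ be a sequence leaving every compact set, with $q_j\in J^+(x_j)$ for some points $x_j\to x(0)$. Suppose that*
$$\limsup_{\delta\downarrow0}\ \sup_j\frac{\tau(x(\delta),q_j)^2}{2\delta}\le R_0<\infty.$$
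*Then there are $\delta_k\to0$ and timelike rays $\sigma_k:[0,b_k)\to M$ from $x(\delta_k)$ with*
$$\langle\sigma_k'(0),x'(\delta_k)\rangle=1,\qquad\limsup b_k\le R_0.$$
*These rays lie in the closure of $\bigcup_jJ^-(q_j)$.*

*Proof.* Fix a small $\delta>0$. For large $j$ we have $x(\delta^2/2)\ll x_j$, so $\tau(x(\delta^2),q_j)$ is bounded below by a positive constant.

Apply Lemma 3 on $[\delta^2,\delta]$ to each $q_j$. The resulting geodesics have affine length at most $R_0+o(1)$ as $\delta\to0$, uniformly in $j$. Their initial velocities lie in the compact set of future causal vectors $V$ along $x$ with $\langle V,x'\rangle=1$.

For fixed $\delta$, their Lorentzian speeds are bounded away from zero, since their lengths are bounded below and their affine lengths are bounded above. The ray given by Lemma 4 as $j\to\infty$ is therefore timelike. Now take a sequence $\delta\to0$. ∎

**Proof of Theorem B(ii).** Fix a small $s_0>0$. Choose a past-directed timelike curve $x$ with $x(0)=\gamma(s_0)$ and $\langle x'(0),\gamma'(s_0)\rangle=1$. For each $\mu>1$, (F2) gives $p_{\mu\delta}\ll x(\delta)$ for small $\delta>0$.

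Let $q_j$ run to the future end of $\gamma$. These points leave every compact set and lie outside $I^+(S)$. By part (i), Proposition 5 applies. The rays it produces lie in the closure of $J^-(\gamma)$, so they avoid the open set $I^+(S)$.

Any limit $V$ of their initial velocities is a future causal vector at $\gamma(s_0)$ whose geodesic also avoids $I^+(S)$. By (F1), this geodesic continues $\gamma|_{[0,s_0]}$ without a corner. The normalization then gives $V=\gamma'(s_0)$. Let $s_0\to0$ and take a diagonal sequence. ∎

**Proof of Theorem A.** Push $S$ slightly along a future timelike vector field to obtain a trapped surface $S'\subset I^+(S)$. By (F4), there are points of $J^+(S')\setminus I^+(S')$ leaving every compact set. By (F1) and Lemma 4, the null geodesics from $S'$ to these points, taken with $\mathsf h$-unit initial velocities, subconverge to a null $S'$-ray normal to $S'$.

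Its initial expansion is negative. Theorem B(ii) gives incomplete timelike rays starting arbitrarily close to $S'$, and hence contained in $I^+(S)$. ∎

## 6. Lipschitz metrics

### 6.1 Definitions and background

Let $g$ be locally Lipschitz. In a chart its Christoffel symbols $\Gamma$ are locally bounded. Define the compact convex set
$$\mathcal F(x)=\bigcap_{\eta>0}\ \bigcap_{|Z|=0}\overline{\operatorname{conv}}\,\{\Gamma(x'):|x'-x|<\eta,\ x'\notin Z\}.$$

- A *geodesic* is a Filippov solution of the geodesic equation: a $C^{1,1}_{\rm loc}$ curve with $-\gamma''\in\mathcal F(\gamma)(\gamma',\gamma')$ almost everywhere.
- A nonempty compact surface $S$ is *trapped* if, for every $p\in S$ and $\Gamma\in\mathcal F(p)$, both future null expansions $\theta_\Gamma$ computed with $\Gamma$ are negative.
- In a chart, $\operatorname{Ric}_{ij}=\partial_kP^k_{ij}+Q_{ij}$, with $P$ linear and $Q$ quadratic in $\Gamma$. So $\operatorname{Ric}$ acts on compactly supported Lipschitz functions. The *distributional NEC* requires $(\operatorname{Ric}_{ij},\varphi X^iX^j)\ge0$ for every test function $\varphi\ge0$ and every local Lipschitz null vector field $X$.

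For smooth metrics these are the usual notions.

Assume that $g$ is globally hyperbolic. We use the following known results.

- The sets $I^\pm$ are open and the push-up property holds [CG].
- The spacetime is strongly causal, $\le$ is closed, and maximizers exist. For compact $N$, the set $J^+(N)\cap J^-(N)$ is compact, and causal curves in it have uniformly bounded $\mathsf h$-length [S].
- The function $\tau$ is finite and continuous [KS].
- A maximizer between chronologically related points, parametrized proportionally to proper time, is a $C^{1,1}$ timelike geodesic. Limits of causal geodesics are geodesics [LLS, §§1, 3].

With these results, the proofs of (F4) and Lemma 4 apply unchanged. It remains to extend (1) and Lemma 3.

### 6.2 Approximation

Let $\star\rho_\varepsilon$ denote mollification in charts, using a partition of unity $(\xi_\beta)$ and a nonnegative kernel, as in [CGHKS, §2.2]. We use [CGHKS, Prop. 3.1]:

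> The difference $\operatorname{Ric}[g\star\rho_\varepsilon]-\operatorname{Ric}[g]\star\rho_\varepsilon$ is bounded in $L^\infty_{\rm loc}$ and tends to zero in $L^p_{\rm loc}$ for every finite $p\ge1$.

Every compact set lies in a relatively compact, causally convex open set $W$. On $W$ put
$$g_\varepsilon=g\star\rho_\varepsilon+C_W\varepsilon\,\mathsf h,$$
with $C_W$ so large that $g_\varepsilon\ge g$ as quadratic forms. For small $\varepsilon$ this is a smooth Lorentzian metric whose cones lie in those of $g$. Hence $(W,g_\varepsilon)$ is globally hyperbolic and $\tau_\varepsilon\le\tau$. Also $g_\varepsilon\to g$ uniformly.

The Christoffel symbols are linear in $\partial g$ with Lipschitz coefficients. So $\Gamma[g_\varepsilon]$ differs by $O(\varepsilon)$ from an average of $\Gamma[g]$ over a ball of radius $O(\varepsilon)$. Consequently $\Gamma[g_\varepsilon]$ is uniformly bounded. Moreover, on a small enough neighbourhood of a given point $p$, independent of $W$, it is as close as we wish to $\mathcal F(p)$ for all small $\varepsilon$.

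**Lemma 6.** *Assume the distributional NEC. Let $e_\varepsilon(x)$ be the maximum of the negative part of $\operatorname{Ric}[g_\varepsilon](X,X)$ over all $g_\varepsilon$-null $X\in T_xM$ with $|X|_{\mathsf h}=1$. Then $e_\varepsilon$ is uniformly bounded and tends to zero in $L^m(W)$.*

*Proof.* Work in finitely many charts. Let $o_\varepsilon(x)$ be $\varepsilon$ plus the mean of $|\partial g-\partial g(x)|$ over the ball of radius $C\varepsilon$ about $x$. This function is uniformly bounded and tends to zero almost everywhere, hence in $L^m$.

Move one derivative onto the kernel, and subtract from $\partial g$ or $P$ its value at $x$. This gives
$$\varepsilon\,|\partial^2(g\star\rho_\varepsilon)|+\varepsilon\,|\operatorname{Ric}[g]\star\rho_\varepsilon|=O(o_\varepsilon).$$
So adding $C_W\varepsilon\mathsf h$ changes the Ricci tensor by $O(o_\varepsilon)$. Likewise, replacing $X$ by a $g(x)$-null vector at distance $O(\varepsilon)$ changes $(\operatorname{Ric}[g]\star\rho_\varepsilon)(X,X)$ by $O(o_\varepsilon)$. By the quoted proposition, it suffices to prove
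$$(\operatorname{Ric}[g]\star\rho_\varepsilon)(X,X)\ge-Co_\varepsilon(x)$$
for bounded $g(x)$-null vectors $X$.

Each chart contributes $(\operatorname{Ric}_{ij},\varphi X^iX^j)$, where $\varphi=\xi_\beta\,\rho_\varepsilon(x-\cdot)$ and the $X^i$ are constants. Using a Lipschitz orthonormal frame, extend $X$ to a null field $\tilde X$ with bounded Lipschitz constant. Put $H^{ij}=\varphi\,(X^iX^j-\tilde X^i\tilde X^j)$. This is supported in a ball of radius $\varepsilon$, with $|H|\le C\varepsilon^{-m-1}$ and $|\partial H|\le C\varepsilon^{-m-2}$. Therefore
$$(\operatorname{Ric}_{ij},H^{ij})=-\int\big(P^k_{ij}-P^k_{ij}(x)\big)\partial_kH^{ij}+\int Q_{ij}H^{ij}=O(o_\varepsilon(x)).$$
The remaining term $(\operatorname{Ric}_{ij},\varphi\tilde X^i\tilde X^j)$ is nonnegative. ∎

### 6.3 The proper time estimate

Let $S$ be trapped and $p\in S$. Choose coordinates $(t,y,\zeta)$ that are centred and orthonormal at $p$, with $\partial_t$ future timelike and $S=\{t=\zeta=0\}$ locally. Put $p_\delta=(-\delta,0,0)$ and
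$$R_0=\max_{\pm,\ \Gamma\in\mathcal F(p)}\frac m{|\theta_\Gamma(\partial_t\pm\partial_\zeta)|}<\infty.$$

**Proposition 7.** *Under the distributional NEC, (1) holds with these $p_\delta$ and $R_0$.*

*Proof.* **Step 1: the screen.** Fix $R>R_0$ and $1<\kappa_0<\kappa$. Place $K$ in the timelike hypersurface $\{\zeta=0\}$.

The expansions of a leaf depend continuously on $(u,a,y)$, the metric coefficients and the Christoffel symbols. Use the computation (12) and §6.2. For small $r$ and then all small $\varepsilon$, the leaves are $g_\varepsilon$-spacelike, both expansions are negative, and $A_z(0)\le\kappa_0$.

To check (S2), take a small $g$-causally convex neighbourhood of $p$, and decrease $r$ so that it contains $K$. The vectors $\gamma_z'(0)$ are close to $\partial_t\pm\partial_\zeta$. Causal curves in the neighbourhood are short and the Christoffel symbols are bounded, so $\zeta$ is strictly monotone along $\gamma_z$ there. A causal curve that leaves the neighbourhood cannot return. Thus $K$ is a screen for $g_\varepsilon$. We fix this $r$, which does not depend on $W$.

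**Step 2: a family of observers.** Fix $\delta\le r^2/(2R)$, a point $q\in I^+(p_\delta)\setminus J^+(S)$, and $0<L<\tau(p_\delta,q)$. Smoothing a maximizer gives a smooth timelike curve $c_0:[0,1]\to M$ from $p_\delta$ to $q$ of length greater than $L$. Take a frame $(E_i)$ along it, and set
$$c_w(v)=\exp^{\mathsf h}_{c_0(v)}\Big(v\sum_iw^iE_i(v)\Big)$$
for $w$ in a small closed ball of $\mathbb R^{m+2}$.

Let $N$ be a compact causally convex set containing $K$ and these curves, and choose $W\supset N$. If the ball and $\varepsilon$ are small, each $c_w$ is $g_\varepsilon$-timelike, has $g_\varepsilon$-length greater than $L$, and avoids $J^+(S)$.

In the rest of the proof, the objects of §3 refer to $g_\varepsilon$. Constants may depend on $N$, but not on $a$ or $\varepsilon$.

**Step 3: the area bound fails only on a small set.** As in the segment inequality used in [CGHKS], we convert a volume integral of curvature into integrals along geodesics.

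For fixed $a$, consider the Borel set
$$\mathcal P_a=\{(z,\lambda):\ z=(u,a,y),\ \lambda>0,\ \gamma_z(\lambda)\in N,\ u_a(\gamma_z(\lambda))=u\}.$$
By monotonicity of $u_a$ and causal convexity of $N$, the admissible $\lambda$ for a given $z$ form an interval $I_z$ starting at $0$, possibly empty. As in Lemma 1, $\gamma_z(I_z)$ avoids $I^+(\Sigma_{u,a})$. So the interior of $I_z$ contains no focal point.

The map $(z,\lambda)\mapsto\gamma_z(\lambda)$ is injective on the part of $\mathcal P_a$ where $\lambda$ is interior to $I_z$. Indeed, two segments meeting at such a point have the same $u$. Following one and then the other gives a causal curve from $\Sigma_{u,a}$ that avoids $I^+(\Sigma_{u,a})$. By (F1) it has no corner, and by (S2) the two segments have the same starting point.

By (3), $\langle\partial_u\gamma_z,\gamma_z'\rangle=-1$ and $\langle Y_i,\gamma_z'\rangle=0$. The volume Jacobian of $(u,y,\lambda)\mapsto\gamma_z(\lambda)$ is therefore $A_z(\lambda)$. Put
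$$\mathcal E(z)=\int_{I_z}e_\varepsilon(\gamma_z(\lambda))^m\,A_z(\lambda)\,d\lambda.$$
By injectivity and Lemma 6, summing over the two sides of $T$,
$$\int\mathcal E(z)\,du\,dy\le\int_Ne_\varepsilon^m\,d\mathrm{vol}_{g_\varepsilon}=:\eta_\varepsilon\longrightarrow0.\tag{13}$$

Causal curves in $N$ have bounded $\mathsf h$-length, and the Christoffel symbols are bounded. As in Lemma 4, it follows that $C^{-1}\le|\gamma_z'|_{\mathsf h}\le C$ on $I_z$, and that $|I_z|\le C$. By (F3), the function $f=A_z^{1/m}$ satisfies $f'(0)<0$ and $f''\le Ce_\varepsilon f$. Hence
$$f(\lambda)\le\kappa_0^{1/m}+C\int_0^\lambda e_\varepsilon f.$$
Gronwall's inequality gives $f\le C$ on $I_z$. Hölder's inequality gives
$$f\le\kappa_0^{1/m}+C\,\mathcal E(z)^{1/m}\quad\text{on }I_z.$$

Call $z$ *bad* if the right side exceeds $\kappa^{1/m}$. By (13), for each $a$ the bad $(u,y)$ have measure $O(\eta_\varepsilon)$. Since $A_z$ and $|I_z|$ are bounded, the bad segments $\gamma_z(I_z)$ fill volume $O(\eta_\varepsilon)$.

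Apply the area formula with $a$ as an additional variable. We obtain a Borel set $\mathcal B_\varepsilon\subset B\times N$ of measure $O(\eta_\varepsilon)$ containing every $(a,x)$ with $x$ on a bad segment for $a$. We add to it the null set $B\times K$. For $(a,c_w(v))\notin\mathcal B_\varepsilon$, contact geodesics exist by Lemma 1, and they satisfy $A_z(s)\le\kappa$.

**Step 4: the limit.** For $v>0$, the map $w\mapsto c_w(v)$ is a diffeomorphism onto its image. The push-forward of $da\,dv\,dw$ under $(a,v,w)\mapsto(a,c_w(v))$ is therefore a finite absolutely continuous measure, independent of $\varepsilon$. So we can choose $w_\varepsilon$ with
$$\big|\{(a,v):(a,c_{w_\varepsilon}(v))\in\mathcal B_\varepsilon\}\big|\to0.$$

Parametrize $c_{w_\varepsilon}$ by $g_\varepsilon$-proper time and stop it at length $L$. The original speeds are uniformly bounded, so Proposition 2 applies with sets $G$ whose complements in $B\times(0,L)$ have measure tending to zero. Letting $\varepsilon\to0$ in (6) gives (11). Let $L\uparrow\tau(p_\delta,q)$ and finish as in §4. ∎

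### 6.4 Proof of Theorem C

We first extend Lemma 3 to $g$. Choose $W\supset J^+(x(\delta_1))\cap J^-(q)$, and apply the lemma to $g_\varepsilon$ for small $\varepsilon$. Since $\tau_\varepsilon\le\tau$, we obtain $g_\varepsilon$-maximizers $\tilde\sigma_\varepsilon:[0,1]\to W$ from $x(\delta_\varepsilon)$ to $q$ with
$$g_\varepsilon\big(\tilde\sigma_\varepsilon'(0),x'(\delta_\varepsilon)\big)\le\frac{\tau(x(\delta_1),q)^2}{2(\delta_1-\delta_0)}.$$
Their initial velocities and $\mathsf h$-lengths are bounded, and so are the Christoffel symbols. The curves are therefore bounded in $C^2$. Along a subsequence, $\delta_\varepsilon\to\delta$ and the curves converge in $C^1$ to a causal curve $\tilde\sigma$ of constant $g$-speed from $x(\delta)$ to $q$.

A $g$-maximizer from $x(\delta)$ to $q$ is $C^1$ and timelike. Perturbing it slightly so that it starts at $x(\delta_\varepsilon)$ shows that
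$$\liminf\tau_\varepsilon(x(\delta_\varepsilon),q)\ge\tau(x(\delta),q).$$
Hence $\tilde\sigma$ is maximizing, and so it is a geodesic. Rescaling proves Lemma 3 for $g$. Proposition 5 follows as before.

By (F4), there are points $q_j\in J^+(S)\setminus I^+(S)$ leaving every compact set. After passing to a subsequence, $q_j\in J^+(x_j)$ with $x_j\in S$ and $x_j\to p\in S$. By Proposition 7, we may apply Proposition 5 to the curve $x(\delta)=p_\delta$. We obtain timelike rays $\sigma_k$ that avoid $I^+(S)$ and satisfy $\limsup b_k\le R_0$. Their initial velocities subconverge to a nonzero causal vector at $p$.

No $\sigma_k$ lies in a compact set. By Lemma 4, a subsequence converges in $C^1_{\rm loc}$ to a ray from $p$ of affine length at most $R_0$. This ray avoids the open set $I^+(S)$, so it is an incomplete null $S$-ray. ∎
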